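\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Amenable subalgebras with diffuse intersection in von~Neumann algebras of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a hyperbolic group or, more generally, a finitely generated group hyperbolic relative to virtually nilpotent subgroups. The Peterson--Thom conjecture for $G$ predicts that amenable subalgebras of $L(G)$ with diffuse intersection generate an amenable subalgebra. We prove a version of this statement that loses a universal constant, and we prove that three such subalgebras are never pairwise transverse. The subalgebras are arbitrary, and $G$ may have property (T). The main tool is a Cotlar identity for the boundary of $G$, which also shows that H\"older functions on $G$ are $L^p$ Fourier multipliers.
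\end{abstract}

\section{Introduction}

A tracial von Neumann algebra $M$ is \emph{solid} if every diffuse subalgebra has amenable relative commutant, and \emph{strongly solid} if the normalizer of every diffuse amenable subalgebra generates an amenable algebra. We say that $M$ has the \emph{Peterson--Thom property} if $Q_1\vee Q_2$ is amenable whenever $Q_1,Q_2\subset M$ are amenable and $Q_1\cap Q_2$ is diffuse. This is the strongest of the three properties. It mirrors the fact that two amenable subgroups of a hyperbolic group with infinite intersection generate an amenable subgroup.

The first two properties are well understood in negative curvature. Ozawa \cite{Oz04} showed that $L(G)$ is solid when $G$ is bi-exact. Bi-exactness holds for hyperbolic groups and for groups hyperbolic relative to amenable subgroups \cite{Oz06}. Oyakawa \cite{Oy} extended this to bi-exact peripheral subgroups, and a relative version appears in \cite{CTY}. Strong solidity was proved for free groups in \cite{OP} and for hyperbolic groups in \cite{CS}, in both cases with the help of weak amenability.

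Much less is known about the third property, which was conjectured for free groups in \cite{PT}. Hayes \cite{Ha} reduced the free case to a strong convergence statement for random matrices, proved in \cite{BeC,BoC}; see also \cite{HJK}. No substitute for these matrix models is known for a general hyperbolic group, for instance one with property (T). The closest result for such groups is the recent theorem of Ariza Mej\'ia, Chifan, Fern\'andez Quero and Ioana \cite{ACFI}, which strengthens \cite{BC}. It gives the desired conclusion when $Q_1=L(H)$ for a maximal amenable subgroup $H$.

In this paper we treat arbitrary amenable subalgebras. For a subalgebra $A\subset M$, put
\[
\cS(A)=\{w\in\cU(M)\mid W^*(A,w)\text{ is amenable}\}.
\]
Thus $\cS(A)$ is the union of the unitary groups of all amenable subalgebras containing $A$. The terminology in the following statement is recalled in Section \ref{Sec:vN}.

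\begin{thm}\label{Thm:main}
Suppose that $G$ is a finitely generated group hyperbolic relative to virtually nilpotent subgroups and that $A\subset L(G)$ is a diffuse subalgebra. Then there are a weakly coarse $L(G)$-bimodule $\cH$ and a tracial vector $\xi\in\cH$ such that
\[
\la w\xi w^*,\xi\ra\ge\frac14\qquad\text{for every }w\in\cS(A).
\]
In particular, $\|\sum_{i=1}^n w_i\otimes\overline{w_i}\|_{\min}\ge n/4$ for all $w_1,\dots,w_n\in\cS(A)$.
\end{thm}

The theorem covers all hyperbolic groups, all lattices in simple Lie groups of rank one with finite center, and all limit groups. By Connes' characterization of amenability, the same statement with $1$ in place of $1/4$ is equivalent to the following.

\begin{conj}\label{Conj:PT}
For $G$ as in Theorem \ref{Thm:main}, $L(G)$ has the Peterson--Thom property.
\end{conj}

We do not prove Conjecture \ref{Conj:PT}. Our second result comes close to it in a different way. Call two subalgebras $Q_1,Q_2$ \emph{transverse} if
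\[
\inf\big\{\|X_1X_2\|_{\min}\;\big|\;X_i\in\mathrm{conv}\{w\otimes\overline w\mid w\in\cU(Q_i)\}\big\}=0 .
\]
The infimum equals $1$ when $Q_1\vee Q_2$ is amenable. Hence the conjecture implies that two amenable subalgebras with diffuse intersection are never transverse. We prove this for three subalgebras.

\begin{thm}\label{Thm:three}
Let $G$ be as in Theorem \ref{Thm:main}. If $Q_1,Q_2,Q_3\subset L(G)$ are amenable and $Q_1\cap Q_2\cap Q_3$ is diffuse, then $Q_1,Q_2,Q_3$ are not pairwise transverse.
\end{thm}

These theorems give an obstruction to embeddings and a local criterion for amenability.

\begin{cor}\label{Cor:amalgam}
Let $G$ be as in Theorem \ref{Thm:main}. Let $\Lambda$ be the free product of three amenable groups $\Lambda_1,\Lambda_2,\Lambda_3$ amalgamated over an infinite subgroup $C$ that has infinite index in each of them. Then $L(\Lambda)$ is not isomorphic to a subalgebra of $L(G)$.
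\end{cor}

An example is $\Lambda=\la t,a_1,a_2,a_3\mid ta_it^{-1}=a_i^2,\ i=1,2,3\ra$.

\begin{cor}\label{Cor:group}
Let $G$ and $A$ be as in Theorem \ref{Thm:main}. If $\cG$ is a group of unitaries with $\cU(A)\subset\cG\subset\cS(A)$, then $\cG''$ is amenable.
\end{cor}

The normalizer of an amenable $A$ is such a group. So Corollary \ref{Cor:group} contains strong solidity, and its proof does not use weak amenability. The absorption theorem of \cite{ACFI} for hyperbolic groups also follows in a few lines (Remark \ref{Rem:absorption}).

The proofs rest on a form of north--south dynamics that is linear in the Fourier coefficients and therefore applies to arbitrary elements of $L(G)$. It is an approximate version of Cotlar's identity for the Hilbert transform \cite{Co}. Exact identities of this kind were found by Mei and Ricard \cite{MR} for free groups, answering a question of Ozawa \cite{Oz10}, and by Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} for groups acting on tree-like structures. We show that the error term can be absorbed by the rapid decay property. Cotlar's argument then gives the following (see Section \ref{Sec:groups} for the definitions).

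\begin{thm}\label{Thm:Lp}
Suppose that $G$ is a finitely generated group with the rapid decay property and that $f\colon G\to\CC$ is H\"older. Then $\sum_g x_g g\mapsto\sum_g f(g)x_g g$ is bounded on $L^p(L(G))$ for every $1<p<\infty$.
\end{thm}

Three other ideas come from earlier work. Houdayer and Ioana \cite{HI} used the multipliers of \cite{MR} in ultrapowers of free products. Producing states on a boundary algebra from central sequences goes back to \cite{Oz04}; see also \cite{DKP}. Finally, Theorem \ref{Thm:three} is a noncommutative relative of Adams' theorem that an amenable treed equivalence relation has at most two ends \cite{Ad}, and of its hyperbolic version in \cite{Bo}.

Section \ref{Section:prelim} collects the facts we use about von Neumann algebras and relatively hyperbolic groups. Section \ref{Sec:overview} explains the argument in the case of subgroups. Section \ref{Sec:Cotlar} proves the Cotlar identity and Theorem \ref{Thm:Lp}, Section \ref{Sec:boundary} derives the key inequality, and Section \ref{Sec:proof} deduces the remaining results.

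\section{Preliminary}\label{Section:prelim}

\subsection{Amenable von Neumann algebras}\label{Sec:vN}

Subalgebras are unital von Neumann subalgebras, and inner products are linear in the first variable. Let $(M,\tau)$ be a tracial von Neumann algebra. An $M$-bimodule is \emph{weakly coarse} if its left and right actions extend to a representation of $M\otimes_{\min}M^{\mathrm{op}}$. We write $\overline w=(w^*)^{\mathrm{op}}$, so that $w\otimes\overline w$ acts by $\xi\mapsto w\xi w^*$. A vector $\xi$ is \emph{tracial} if $\la x\xi,\xi\ra=\la\xi x,\xi\ra=\tau(x)$ for all $x\in M$. It is \emph{$P$-central} if $x\xi=\xi x$ for all $x\in P$.

By \cite{Con}, a subalgebra $P\subset M$ is amenable if and only if some weakly coarse $M$-bimodule contains a tracial $P$-central vector. We also need the local form of this fact.

\begin{lem}\label{Lem:summand}
Let $P\subset M$ be a subalgebra and $e$ a central projection of $P$. If a weakly coarse $M$-bimodule contains a nonzero $P$-central vector $\zeta$ with $e\zeta=\zeta$, then $Pe$ has a nonzero amenable direct summand.
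\end{lem}

\begin{proof}
The functional $\la\,\cdot\,\zeta,\zeta\ra$ is a normal trace on $P$. Its support is a nonzero central projection $z\le e$, and the $P$-bimodule $\overline{P\zeta}$ is isomorphic to $L^2(Pz)$. Hence $L^2(Pz)$ is weakly coarse, which means that $Pz$ is amenable.
\end{proof}

For any von Neumann algebra $\cB$, the standard form $L^2(\cB)$ is a $\cB$-bimodule with a self-dual positive cone. Every normal positive functional $\varphi$ is implemented by a unique vector $\varphi^{1/2}$ in the cone. We write $\xi\le\eta$ if $\eta-\xi$ lies in the cone.

\begin{prop}\label{Prop:standard}
Let $\varphi,\psi$ be normal positive functionals on $\cB$.
\begin{itemize}
\item[(1)] For $b\in\cB$, the map $\xi\mapsto b\xi b^*$ preserves the cone. If $w$ is a unitary and $\varphi(w^*\cdot w)=\varphi$, then $w\varphi^{1/2}w^*=\varphi^{1/2}$.
\item[(2)] If $\varphi\le\psi$, then $\varphi^{1/2}\le\psi^{1/2}$.
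\item[(3)] If $\la\varphi^{1/2},\psi^{1/2}\ra=0$, then $\varphi$ and $\psi$ have orthogonal supports.
\item[(4)] If $\cB$ is generated by a representation of a nuclear $C^*$-algebra, then $L^2(\cB)$ is a weakly coarse $M$-bimodule for every tracial subalgebra $M\subset\cB$.
\end{itemize}
\end{prop}

See \cite{Ar,Haa} for (1)--(3). Part (4) holds because such an algebra $\cB$ is semidiscrete \cite[Chapters 3 and 9]{BO}.

\subsection{Ultrapowers}

Fix a free ultrafilter $\omega$ on $\mathbb N$; limits of sequences are taken along $\omega$. We regard $L^2(M^\omega)$ as the closure of $M^\omega$ in the Hilbert space ultrapower $L^2(M)^\omega$. The left and right actions of $M$ on $L^2(M^\omega)$ are normal. We put
\[
\cK=L^2(M^\omega)\ominus L^2(M).
\]
This is an $M$-bimodule, and it is invariant under $\xi\mapsto\xi^*$. A vector of $L^2(M^\omega)$ lies in $\cK$ exactly when a sequence representing it tends weakly to $0$.

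\begin{lem}\label{Lem:L4}
A sequence that is bounded in $L^4(M)$ represents a vector of $L^2(M^\omega)$.
\end{lem}

\begin{proof}
For $x\in L^4(M)$ and $R>0$, the element $x1_{[0,R]}(|x|)$ has operator norm at most $R$ and lies within $\|x\|_4^2/R$ of $x$ in $L^2(M)$.
\end{proof}

\begin{lem}\label{Lem:central}
If $Q\subset M$ is diffuse and amenable with separable predual, then there is a unitary $v\in Q'\cap M^\omega$ that lies in $\cK$.
\end{lem}

\begin{proof}
By \cite{Con}, $Q$ is a direct sum of algebras $Z_n\otimes M_n(\CC)$ with $Z_n$ abelian and diffuse (or zero), and of an algebra $Z\overline\otimes R$ with $Z$ abelian and $R$ the hyperfinite $\mathrm{II}_1$ factor. Each summand contains an asymptotically central sequence of unitaries tending weakly to $0$. Take the direct sum of these sequences.
\end{proof}

\subsection{Relatively hyperbolic groups}\label{Sec:groups}

Let $G$ be a group with a fixed finite generating set. We denote the word length by $|g|$, the sphere of radius $n$ by $S_n$, and the Gromov product by
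\[
(g|h)=\tfrac12\big(|g|+|h|-|g^{-1}h|\big).
\]
We identify $L^2(L(G))$ with $\ell^2(G)$ and write $x=\sum_g x_gg$. The operator norm is denoted by $\|x\|$.

\begin{defn}
$G$ has the \emph{rapid decay property} if there is a polynomial $R$ with $R(n)\ge1$ such that $\|x\|\le R(n)\|x\|_2$ for every $n$ and every $x$ supported on $S_n$.
\end{defn}

\begin{defn}
A function $f\colon G\to\CC$ is \emph{H\"older} if there are $C>0$ and $0<\mu<1$ such that $|f(g)-f(h)|\le C\mu^{(g|h)}$ for all $g,h\in G$.
\end{defn}

Taking $h=1$ shows that H\"older functions are bounded.

Given $0<\lambda<1$, assign the length $\lambda^{d(1,e)}$ to each edge $e$ of the Cayley graph. The resulting path metric $\delta_\lambda$ on $G$ is the \emph{Floyd metric}. The completion $\overline G$ is compact, and $\partial G=\overline G\setminus G$ is the \emph{Floyd boundary}. Left translations are bi-Lipschitz for $\delta_\lambda$. Hence the $\delta_\lambda$-Lipschitz functions form a $G$-invariant dense $*$-subalgebra $\cF\subset C(\overline G)$. The next lemma is essentially due to Karlsson \cite{Ka}.

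\begin{lem}\label{Lem:Floyd}
Every $f\in\cF$ is H\"older.
\end{lem}

\begin{proof}
Take a geodesic from $g$ to $h$, let $m$ be a vertex on it closest to $1$, and put $r=|m|$. Since $|g^{-1}h|\ge(|g|-r)+(|h|-r)$, we have $r\ge(g|h)$. A vertex of the geodesic at distance $j$ from $m$ has length at least $\max(r,j-r)$. Therefore
\[
\delta_\lambda(g,h)\le2\sum_{j\ge0}\lambda^{\max(r,j-r)}\le C(1+r)\lambda^r\le C'\lambda^{(g|h)/2}.\qedhere
\]
\end{proof}

Relative hyperbolicity enters only through the following statement.

\begin{prop}\label{Prop:groups}
Suppose that $G$ is a finitely generated group hyperbolic relative to virtually nilpotent subgroups. Then $G$ has the rapid decay property, and for some $\lambda$ the action of $G$ on $\partial G$ is topologically amenable.
\end{prop}

\begin{proof}
Groups of polynomial growth have the rapid decay property \cite{Jo}, and this property passes from the peripheral subgroups to $G$ \cite{DS}. For the second claim we may assume that $G$ is not amenable. Since the peripheral subgroups are amenable, the action of $G$ on its Bowditch boundary is amenable \cite[Theorem 1]{Oz06}. By \cite{Ge}, for some $\lambda$ there is a continuous equivariant map from $\partial G$ to the Bowditch boundary. Amenability pulls back along such maps.
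\end{proof}

\section{Main theorem}

\subsection{Overview of proof}\label{Sec:overview}

Suppose first that $g$ is an element of infinite order in a hyperbolic group, with fixed points $g^\pm$ on the boundary. An amenable subgroup containing $g$ preserves a probability measure $\nu$ on the boundary. By north--south dynamics,
\begin{equation}\label{Eq:model}
\nu\le\delta_{g^+}+\delta_{g^-}.
\end{equation}
The right-hand side does not depend on the subgroup, and its total mass is $2$.

For a diffuse abelian subalgebra $A$, the powers of $g$ are replaced by a weakly null sequence $u$ of unitaries of $A$. Measures are replaced by normal states on a von Neumann algebra $\cB$ generated by $L(G)$ and $C(\partial G)$. The sequences $u$ and $u^*$ define states that play the roles of $\delta_{g^+}$ and $\delta_{g^-}$. An amenable subalgebra $Q\supset A$ defines a $Q$-invariant state through a central sequence $v$.

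The difficulty is that the unitaries of $A$ are infinite linear combinations of group elements, so we cannot apply north--south dynamics pointwise. We use it in the following form. If $g$ is long, then for every $h$ either $gh$ points in nearly the same direction as $g$, or $h$ points in nearly the same direction as $g^{-1}$. In other words,
\[
\big(f_1(gh)-f_1(g)\big)\big(f_2(h)-f_2(g^{-1})\big)
\]
is small for H\"older functions $f_1,f_2$. Expanding this product gives an identity between four Fourier multipliers, valid for all elements of $L(G)$ up to a controlled error. Applied to the commuting unitaries $u$ and $v$, it yields a version of \eqref{Eq:model}.

\subsection{Cotlar identity}\label{Sec:Cotlar}

In this section $G$ is a finitely generated group with the rapid decay property, and $M=L(G)$. For functions $f,x$ on $G$, let $m_fx$ be their pointwise product, and put $\check f(g)=f(g^{-1})$. Note that
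\begin{equation}\label{Eq:adjoint}
(m_fx)^*=m_{\check{\bar f}}(x^*).
\end{equation}
Fix H\"older functions $f_1,f_2$. For $x,y\in\ell^2(G)$, define bounded functions on $G$ by
\begin{align*}
D(x,y)&=m_{f_1}(x\,m_{f_2}y)-m_{f_1}\big((m_{\check f_2}x)y\big)-(m_{f_1}x)(m_{f_2}y)+(m_{f_1}m_{\check f_2}x)y,\\
E(x,y)&=(m_{f_1}x)(m_{\check f_2}y)-m_{f_1}(x\,m_{\check f_2}y)-m_{\check f_2}\big((m_{f_1}x)y\big)+m_{f_1}m_{\check f_2}(xy).
\end{align*}
The products of two elements of $\ell^2(G)$ here are convolutions, so all the sums involved converge absolutely.

\begin{lem}\label{Lem:Cotlar}
There is a summable sequence $(c_n)_{n\ge0}$ of positive numbers such that the following hold.
\begin{itemize}
\item[(1)] $\|D(x,y)\|_2\le\|y\|_2\sum_nc_n\|x1_{S_n}\|_2$ for all $x,y\in\ell^2(G)$.
\item[(2)] $\|E(x,y)\|\le\|x\|_2\|y\|_2\sum_nc_n$ for all $x,y\in\CC G$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\mu<1$ that works in the H\"older condition for both functions, and let $C$ be the product of the two corresponding constants. Put $c_n=C\mu^nR(n)^2$. We write $x^+$ for the function $g\mapsto|x_g|$.

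(1) The coefficient of $D(x,y)$ at $k\in G$ is
\[
\sum_{gh=k}x_gy_h\big(f_1(gh)-f_1(g)\big)\big(f_2(h)-f_2(g^{-1})\big).
\]
The definition of the Gromov product gives $(g|gh)+(g^{-1}|h)=|g|$. So the product of the two brackets is at most $C\mu^{|g|}$ in absolute value, and
\[
D(x,y)^+\le C\sum_n\mu^n\,(x^+1_{S_n})\,y^+
\]
pointwise. Rapid decay bounds the $\ell^2$-norm of the $n$-th convolution by $R(n)\|x1_{S_n}\|_2\|y\|_2$. This proves (1).

(2) The coefficient of $E(x,y)$ at $k$ is
\[
\sum_{gh=k}x_gy_h\big(f_1(g)-f_1(k)\big)\big(f_2(h^{-1})-f_2(k^{-1})\big).
\]
For $k=gh$ we have $(g|k)+(h^{-1}|k^{-1})=|k|$. Hence $E(x,y)^+\le C\mu^n\,x^+y^+$ on $S_n$. If $z$ is supported on $S_n$, then
\[
|\la x^+y^+,z\ra|=|\la x^+,z(y^+)^*\ra|\le R(n)\|z\|_2\|x\|_2\|y\|_2 .
\]
Thus $\|E(x,y)1_{S_n}\|_2\le C\mu^nR(n)\|x\|_2\|y\|_2$. A second application of rapid decay gives $\|E(x,y)1_{S_n}\|\le c_n\|x\|_2\|y\|_2$, and we sum over $n$.
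\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Lp}]
Put $g=\check{\bar f}$. By \eqref{Eq:adjoint}, $m_f$ and $m_g$ have the same norm $\gamma_p\in[0,\infty]$ on $L^p(M)$. Clearly $\gamma_2<\infty$. Suppose that $p\ge2$ and $\gamma_p<\infty$. Let $x\in\CC G$, and take $f_1=f$, $f_2=\bar f$ and $y=x^*$ in the definition of $E$. We obtain
\[
(m_fx)(m_fx)^*=m_f\big(x(m_fx)^*\big)+m_g\big((m_fx)x^*\big)-m_fm_g(xx^*)+E(x,x^*).
\]
H\"older's inequality and Lemma \ref{Lem:Cotlar} (2) now give
\[
\|m_fx\|_{2p}^2\le2\gamma_p\|x\|_{2p}\|m_fx\|_{2p}+\Big(\gamma_p^2+\sum_nc_n\Big)\|x\|_{2p}^2 .
\]
Since $\CC G$ is dense in $L^{2p}(M)$, it follows that $\gamma_{2p}<\infty$. By induction and interpolation, $\gamma_p<\infty$ for all $2\le p<\infty$. The adjoint of $m_f$ is $m_{\bar f}$, so duality gives the case $1<p<2$.
\end{proof}

\subsection{Boundary algebra}\label{Sec:boundary}

From now on $G$ is an infinite group as in Theorem \ref{Thm:main}, $\lambda$ is given by Proposition \ref{Prop:groups}, and $M=L(G)$.

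For $f\in\cF$, let $m_f$ act term by term on $L^2(M)^\omega$. By Lemma \ref{Lem:Floyd} and Theorem \ref{Thm:Lp}, it maps bounded sequences in $M$ to bounded sequences in $L^4(M)$. So it preserves $L^2(M^\omega)$, by Lemma \ref{Lem:L4}. Both $m_f$ and its adjoint $m_{\bar f}$ preserve $L^2(M)$, hence $m_f$ preserves $\cK$.

\begin{defn}
The \emph{boundary algebra} $\cB$ is the von Neumann algebra on $\cK$ generated by the left action of $G$ and the operators $m_f$, $f\in\cF$.
\end{defn}

The left action of $M$ on $\cK$ is normal. It is faithful because $\cK$ contains a unitary of $M^\omega$. We therefore regard $M$ as a subalgebra of $\cB$. For $T\in\cB$ and $\zeta\in\cK$, put
\[
\zeta T=(T^*\zeta^*)^* .
\]
This extends the right action of $M$, and $\zeta m_f=m_{\check f}\zeta$ by \eqref{Eq:adjoint}.

\begin{lem}\label{Lem:boundary}
The following hold.
\begin{itemize}
\item[(1)] The left and right actions of $\cB$ on $\cK$ commute.
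\item[(2)] $L^2(\cB)$ is a weakly coarse $M$-bimodule.
\end{itemize}
\end{lem}

\begin{proof}
If $f\in c_0(G)$, then $m_f$ is compact on $\ell^2(G)$, so it vanishes on $\cK$.

(1) Let $f\in\cF$ and $g\in G$. Since $(h|hg)\ge|h|-|g|$, the function $h\mapsto f(hg)-f(h)$ lies in $c_0(G)$. Hence $m_f$ commutes with right multiplication by $g$ on $\cK$. Conjugating by $\zeta\mapsto\zeta^*$, we see that $m_{\check f}$ commutes with left multiplication by $g$. The remaining pairs of generators already commute on $\ell^2(G)$. Both actions are normal, so (1) follows.

(2) The map $f\mapsto m_f$ extends by continuity to $C(\overline G)$ and vanishes on $c_0(G)$. Together with the left action of $G$, it gives a covariant representation of $(C(\partial G),G)$ that generates $\cB$. The action on $\partial G$ is amenable, so the full crossed product $C(\partial G)\rtimes G$ is nuclear \cite[Chapter 4]{BO}. Apply Proposition \ref{Prop:standard} (4).
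\end{proof}

For the rest of this section, $A\subset M$ is a diffuse abelian subalgebra. We fix a sequence $u_n\in\cU(A)$ tending weakly to $0$, and put $u=(u_n)\in\cK$. We also fix a unitary $v\in A'\cap M^\omega$ that lies in $\cK$. Note that
\begin{equation}\label{Eq:v}
u_nv=vu_n,\qquad \la xv,yv\ra=\la x,y\ra\quad(x,y\in L^2(M)),
\end{equation}
and that $xv\in\cK$ for $x\in L^2(M)$.

For $\zeta\in\cK$, we denote by $(\zeta_n)$ any sequence in $L^2(M)$ representing $\zeta$. For $S,T\in\cB$, define
\begin{align*}
I_1(S,T)&=\lim_n\la Su_nTv,\,vu_n\ra, &
I_2(S,T)&=\lim_n\la S\big((uT)_nv\big),\,vu_n\ra,\\
I_3(S,T)&=\lim_n\la Tv,\,(Su)_n^*\,vu_n\ra, &
I_4(S,T)&=\la SuT,\,u\ra .
\end{align*}
In these formulas $v$ is a fixed element of $M^\omega$, while $u_n\in M$ varies. Since $S^*(vu_n)=(S^*v)u_n$ by Lemma \ref{Lem:boundary} (1), we have
\begin{equation}\label{Eq:bounds}
\begin{aligned}
|I_1|&\le\|S^*v\|_2\|Tv\|_2, &\qquad |I_2|&\le\|S^*v\|_2\|uT\|_2,\\
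|I_3|&\le\|Su\|_2\|Tv\|_2, & |I_4|&\le\|S^*u\|_2\|uT\|_2 .
\end{aligned}
\end{equation}
The same estimates show that $I_2$ and $I_3$ do not depend on the choice of representing sequences.

\begin{lem}\label{Lem:identity}
For all $S,T\in\cB$, we have $I_1(S,T)+I_4(S,T)=I_2(S,T)+I_3(S,T)$.
\end{lem}

\begin{proof}
The four forms are bilinear, and by \eqref{Eq:bounds} they are separately continuous for the $*$-strong topology. The span of $\{m_fg\mid f\in\cF,\ g\in G\}$ equals the span of $\{gm_f\mid f\in\cF,\ g\in G\}$, and it is a $*$-strongly dense $*$-subalgebra of $\cB$. We may therefore assume that
\[
S=m_{f_1}g_1,\qquad T=g_2m_{f_2}\qquad(f_1,f_2\in\cF,\ g_1,g_2\in G).
\]
Put $x_n=g_1u_ng_2$ and $x=(x_n)\in\cK$. By Lemma \ref{Lem:boundary} (1), the following equalities hold in $\cK$:
\[
g_1(uT)=m_{\check f_2}x,\qquad(Su)g_2=m_{f_1}x,\qquad SuT=m_{f_1}m_{\check f_2}x .
\]
Write $v=(v_k)$ with $v_k\in\cU(M)$. Using these equalities, and \eqref{Eq:v} for the last line, we get
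\begin{align*}
I_1&=\lim_n\lim_k\la m_{f_1}(x_n\,m_{f_2}v_k),\,v_ku_n\ra,\\
I_2&=\lim_n\lim_k\la m_{f_1}\big((m_{\check f_2}x_n)v_k\big),\,v_ku_n\ra,\\
I_3&=\lim_n\lim_k\la (m_{f_1}x_n)(m_{f_2}v_k),\,v_ku_n\ra,\\
I_4&=\lim_n\lim_k\la (m_{f_1}m_{\check f_2}x_n)v_k,\,v_ku_n\ra .
\end{align*}
The product in the third line lies in $L^2(M)$ by Theorem \ref{Thm:Lp}. Hence, by Lemma \ref{Lem:Cotlar} (1),
\[
|I_1-I_2-I_3+I_4|=\Big|\lim_n\lim_k\la D(x_n,v_k),v_ku_n\ra\Big|\le\lim_n\sum_jc_j\|x_n1_{S_j}\|_2 .
\]
The last limit is $0$, because $\|x_n\|_2=1$, $x_n\to0$ weakly, each $S_j$ is finite, and $\sum_jc_j<\infty$.
\end{proof}

The following proposition is the analogue of \eqref{Eq:model}.

\begin{prop}\label{Prop:key}
Let $p\in\cB$ be a projection commuting with $A$.
\begin{itemize}
\item[(1)] $\|pv\|_2\le\|pu\|_2+\|pu^*\|_2$.
\item[(2)] If $pv=v$, then $\|pu\|_2^2+\|pu^*\|_2^2=1+\|pup\|_2^2$.
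\end{itemize}
\end{prop}

\begin{proof}
Apply Lemma \ref{Lem:identity} with $S=T=p$. Since $p$ commutes with $u_n$,
\[
pu_npv=p(u_nv)=p(vu_n)=(pv)u_n ,
\]
so $I_1=\|pv\|_2^2$. The left and right actions of $p$ are commuting projections on $\cK$, so $I_4=\|pup\|_2^2$. Therefore
\begin{equation}\label{Eq:key}
\|pv\|_2^2+\|pup\|_2^2=I_2+I_3 .
\end{equation}
Note also that $\|up\|_2=\|pu^*\|_2$.

By \eqref{Eq:bounds}, the right-hand side of \eqref{Eq:key} is at most $\|pv\|_2(\|up\|_2+\|pu\|_2)$. This proves (1).

If $pv=v$, then $p(vu_n)=vu_n=u_nv$, and \eqref{Eq:v} gives
\[
I_2=\lim_n\la(up)_nv,u_nv\ra=\|up\|_2^2,\qquad
I_3=\lim_n\la(pu)_nv,u_nv\ra=\|pu\|_2^2 .
\]
Substituting in \eqref{Eq:key} proves (2).
\end{proof}

\subsection{Proof of main theorem}\label{Sec:proof}

In all the statements we may replace the given diffuse subalgebra by a diffuse abelian subalgebra of it. We denote this abelian subalgebra by $A$ and choose $u$ as in Section \ref{Sec:boundary}. Define a normal state on $\cB$ by
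\[
\psi(T)=\tfrac12\big(\la Tu,u\ra+\la Tu^*,u^*\ra\big),
\]
and put $\xi=\psi^{1/2}\in L^2(\cB)$. Since $\psi|_M=\tau$, the vector $\xi$ is tracial for $M$.

For each amenable subalgebra $Q$ with $A\subset Q\subset M$, choose a unitary $v_Q\in Q'\cap M^\omega$ that lies in $\cK$ (Lemma \ref{Lem:central}). Put
\[
\varphi_Q(T)=\la Tv_Q,v_Q\ra,\qquad\xi_Q=\varphi_Q^{1/2}.
\]
For $w\in\cU(Q)$ and $T\in\cB$, Lemma \ref{Lem:boundary} (1) gives
\[
\varphi_Q(w^*Tw)=\la T(v_Qw),v_Qw\ra=\varphi_Q(T).
\]
So $\xi_Q$ is a $Q$-central unit vector, and it is tracial for $M$. In the same way, $\psi$ is invariant under conjugation by $\cU(A)$, because $u$ commutes with $A$.

\begin{prop}\label{Prop:domination}
For every amenable subalgebra $Q\supset A$, we have $\varphi_Q\le4\psi$ and $\xi_Q\le2\xi$.
\end{prop}

\begin{proof}
The normal self-adjoint functional $\varphi_Q-4\psi$ is invariant under conjugation by $\cU(A)$. By uniqueness of the Jordan decomposition, the support $p$ of its positive part commutes with $A$. Proposition \ref{Prop:key} (1) gives
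\[
\varphi_Q(p)=\|pv_Q\|_2^2\le2\big(\|pu\|_2^2+\|pu^*\|_2^2\big)=4\psi(p).
\]
So the positive part is zero, that is, $\varphi_Q\le4\psi$. The second inequality follows from Proposition \ref{Prop:standard} (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Take $\cH=L^2(\cB)$, which is weakly coarse by Lemma \ref{Lem:boundary} (2), and the vector $\xi$ above. Let $w\in\cS(A)$ and $Q=W^*(A,w)$. By Proposition \ref{Prop:domination} we have $\xi\ge\frac12\xi_Q$. Since $w\xi_Qw^*=\xi_Q$, we also have $w\xi w^*\ge\frac12\xi_Q$. Vectors in the cone have nonnegative inner products, so
\[
\la w\xi w^*,\xi\ra\ge\tfrac12\la\xi_Q,\xi\ra\ge\tfrac14\|\xi_Q\|^2=\tfrac14 .
\]
The norm estimate follows by summing this inequality over $w_1,\dots,w_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:three}]
Here $A\subset Q_1\cap Q_2\cap Q_3$. Let $p_i\in\cB$ be the support of $\varphi_{Q_i}$. It commutes with $Q_i$, hence with $A$, and $p_iv_{Q_i}=v_{Q_i}$. By Proposition \ref{Prop:key} (2),
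\begin{equation}\label{Eq:half}
\psi(p_i)\ge\tfrac12\qquad(i=1,2,3).
\end{equation}
Every $X_i\in\mathrm{conv}\{w\otimes\overline w\mid w\in\cU(Q_i)\}$ fixes $\xi_{Q_i}$, and so does $X_i^*$. Since $L^2(\cB)$ is weakly coarse,
\[
\la\xi_{Q_j},\xi_{Q_i}\ra=\la X_iX_j\xi_{Q_j},\xi_{Q_i}\ra\le\|X_iX_j\|_{\min}.
\]
If $Q_i$ and $Q_j$ are transverse, it follows that $\la\xi_{Q_j},\xi_{Q_i}\ra=0$, and then $p_ip_j=0$ by Proposition \ref{Prop:standard} (3). If all three pairs were transverse, \eqref{Eq:half} would give $\psi(p_1+p_2+p_3)\ge3/2$ for a projection $p_1+p_2+p_3$. This is impossible because $\psi$ is a state.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:amalgam}]
The algebras $L(\Lambda_i)$ are amenable and contain the diffuse algebra $L(C)$. The minimal tensor norm does not depend on the ambient algebra. So, by Theorem \ref{Thm:three}, it suffices to show that $L(\Lambda_i)$ and $L(\Lambda_j)$ are transverse for $i\ne j$.

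Choose $a_1,\dots,a_N\in\Lambda_i$ in distinct left cosets of $C$, and likewise $b_1,\dots,b_N\in\Lambda_j$. Put $\alpha=\frac1N\sum_ka_k$ and $\beta=\frac1N\sum_kb_k$, acting on $\ell^2(\Lambda_i*_C\Lambda_j)$. Let $Z$ be the set of elements whose normal form begins with a letter of $\Lambda_i\setminus C$. The sets $a_kZ^c$ are pairwise disjoint, and so are the sets $b_kZ$. Hence $\|\alpha1_{Z^c}\|\le N^{-1/2}$ and $\|\beta1_Z\|\le N^{-1/2}$, which gives
\[
\|\alpha\beta^*\|\le\|\alpha1_{Z^c}\|+\|1_Z\beta^*\|\le2N^{-1/2}.
\]
By Fell's absorption principle, the left-hand side equals $\|X_iX_j\|_{\min}$ for $X_i=\frac1N\sum_ka_k\otimes\overline{a_k}$ and $X_j=\frac1N\sum_kb_k^{-1}\otimes\overline{b_k^{-1}}$. Let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:group}]
Put $P=\cG''$ and suppose that $P$ is not amenable. Then there is a nonzero central projection $e\in P$ such that $Pe$ has no nonzero amenable direct summand. Let $w\in\cG$. The algebra $Q=W^*(A,w,e)$ is amenable, since $e$ commutes with the amenable algebra $W^*(A,w)$. By Propositions \ref{Prop:domination} and \ref{Prop:standard} (1), both $e\xi e$ and $w(e\xi e)w^*$ dominate $\frac12e\xi_Qe=\frac12e\xi_Q$. Therefore
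\[
\la w(e\xi e)w^*,e\xi e\ra\ge\tfrac14\|e\xi_Q\|^2=\tfrac14\tau(e)\qquad(w\in\cG).
\]
Let $\zeta$ be the vector of minimal norm in the closed convex hull of $\{w(e\xi e)w^*\mid w\in\cG\}$. It is nonzero by this inequality, and it is fixed by conjugation by $\cG$. Thus $\zeta$ is $P$-central and $e\zeta=\zeta$, which contradicts Lemma \ref{Lem:summand}.
\end{proof}

\begin{rem}\label{Rem:absorption}
Suppose that $G$ is hyperbolic and that $H<G$ is an infinite maximal amenable subgroup. Let $z\in\cB$ be the spectral projection corresponding to the two limit points of $H$ in the Gromov boundary. Then $z$ commutes with $L(H)$, and $zgz=0$ for $g\notin H$. Hence $zyz=E_{L(H)}(y)z$ for all $y\in M$.

Let $Q\subset M$ be amenable with $Q\cap L(H)$ diffuse, and choose $A\subset Q\cap L(H)$. Then $zu=u$ and $zu^*=u^*$. Proposition \ref{Prop:key} (1) with $p=1-z$ gives $zv_Q=v_Q$. For $y\in Q$ we obtain
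\[
yv_Q=v_Qy=z(v_Qy)=zyzv_Q=E_{L(H)}(y)v_Q,
\]
so $Q\subset L(H)$. This is the absorption theorem of \cite{ACFI} for hyperbolic groups.
\end{rem}

\begin{rem}
The argument stops at three subalgebras for the following reason. The equality in Proposition \ref{Prop:key} (2) says that $(1-p)u(1-p)=0$. If two transverse amenable subalgebras $Q_1,Q_2$ contain $A$, then in the notation of the proof of Theorem \ref{Thm:three} it follows that
\[
u=p_1up_2+p_2up_1 .
\]
So $A$ behaves like the diagonal subgroup of $SL_2(\mathbb R)$, and $Q_1,Q_2$ behave like the two Borel subgroups containing it. For subgroups of a hyperbolic group, discreteness rules out this configuration. We do not know how to rule it out for subalgebras.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ad}
S.~Adams, \emph{Trees and amenable equivalence relations}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 1--14.

\bibitem{Ar}
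H.~Araki, \emph{Some properties of modular conjugation operator of von Neumann algebras and a non-commutative Radon--Nikodym theorem with a chain rule}, Pacific J. Math. \textbf{50} (1974), 309--354.

\bibitem{ACFI}
J.~F. Ariza Mej\'ia, I.~Chifan, A.~Fern\'andez Quero, and A.~Ioana, \emph{Amenable absorption in von Neumann algebras of hyperbolic groups}, arXiv:2606.10105.

\bibitem{BeC}
S.~Belinschi and M.~Capitaine, \emph{Strong convergence of tensor products of independent G.U.E. matrices}, arXiv:2205.07695.

\bibitem{BoC}
C.~Bordenave and B.~Collins, \emph{Norm of matrix-valued polynomials in random unitaries and permutations}, arXiv:2304.05714.

\bibitem{BC}
R.~Boutonnet and A.~Carderi, \emph{Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups}, Geom. Funct. Anal. \textbf{25} (2015), 1688--1705.

\bibitem{Bo}
L.~Bowen, \emph{Equivalence relations that act on bundles of hyperbolic spaces}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 2447--2492.

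\bibitem{BO}
N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics, vol.~88, American Mathematical Society, 2008.

\bibitem{CS}
I.~Chifan and T.~Sinclair, \emph{On the structural theory of $\mathrm{II}_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 1--33.

\bibitem{CTY}
I.~Chifan, K.~Toyosawa, and Z.~Yang, \emph{Relative biexactness for relative hyperbolic groups and some applications}, arXiv:2608.23991.

\bibitem{Con}
A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{Co}
M.~Cotlar, \emph{A unified theory of Hilbert transforms and ergodic theorems}, Rev. Mat. Cuyana \textbf{1} (1955), 105--167.

\bibitem{DKP}
C.~Ding, S.~Kunnawalkam Elayavalli, and J.~Peterson, \emph{Properly proximal von Neumann algebras}, Duke Math. J. \textbf{172} (2023), 2821--2894.

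\bibitem{DS}
C.~Dru\c{t}u and M.~Sapir, \emph{Relatively hyperbolic groups with rapid decay property}, Int. Math. Res. Not. (2005), no.~19, 1181--1194.

\bibitem{Ge}
V.~Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. \textbf{22} (2012), 1361--1399.

\bibitem{GPX}
A.~Gonz\'alez-P\'erez, J.~Parcet, and R.~Xia, \emph{Noncommutative Cotlar identities for groups acting on tree-like structures}, arXiv:2209.05298.

\bibitem{Haa}
U.~Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem{Ha}
B.~Hayes, \emph{A random matrix approach to the Peterson--Thom conjecture}, Indiana Univ. Math. J. \textbf{71} (2022), 1243--1297.

\bibitem{HJK}
B.~Hayes, D.~Jekel, and S.~Kunnawalkam Elayavalli, \emph{Consequences of the random matrix solution to the Peterson--Thom conjecture}, arXiv:2308.14109.

\bibitem{HI}
C.~Houdayer and A.~Ioana, \emph{Asymptotic freeness in tracial ultraproducts}, Forum Math. Sigma \textbf{12} (2024).

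\bibitem{Jo}
P.~Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

\bibitem{Ka}
A.~Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra \textbf{31} (2003), 5361--5376.

\bibitem{MR}
T.~Mei and \'E.~Ricard, \emph{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem{Oy}
K.~Oyakawa, \emph{Bi-exactness of relatively hyperbolic groups}, arXiv:2207.08113.

\bibitem{Oz04}
N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004), 111--117.

\bibitem{Oz06}
N.~Ozawa, \emph{Boundary amenability of relatively hyperbolic groups}, Topology Appl. \textbf{153} (2006), 2624--2630.

\bibitem{Oz10}
N.~Ozawa, \emph{A comment on free group factors}, Banach Center Publ. \textbf{89} (2010), 241--245.

\bibitem{OP}
N.~Ozawa and S.~Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010), 713--749.

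\bibitem{PT}
J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\end{thebibliography}

\end{document}
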